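\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\tO}{\widetilde O}
\newcommand{\ed}{\mathrm{ed}}
\newcommand{\est}{\mathrm{est}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\raw}{\mathrm{raw}}
\newcommand{\spc}{\mathrm{sp}}
\newcommand{\slk}{\mathrm{slack}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbb E}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\title{$(1+\epsilon)$-Approximate Online Pattern Matching\\ in Sub-polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a pattern $P$ of length $w$ and a text $T$ of length $n$, let $k_t$ be the least edit distance between $P$ and a substring of $T$ that ends at position $t$. Chakraborty, Das and Kouck\'y approximated $k_1,\dots,k_n$ within a constant factor in time $\tO(nw^{3/4})$. Their online algorithm spends about $w^{47/54}$ time per symbol and has an extra additive error $w^{8/9}$.

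For every fixed $\epsilon>0$ we approximate all $k_t$ within a factor $1+\epsilon$, with no additive error, in time $\tO(nw^{o(1)})$. The algorithm also works online, in worst-case time $\tO(w^{o(1)})$ per symbol. A second online algorithm has the same accuracy and needs $\tO(w^{4/5+o(1)})$ amortized time and $\tO(w^{4/5+o(1)})$ space besides the pattern. All the algorithms are randomized.

The main tool is a data structure for a growing string of length $N$. It approximates the edit distance $d$ of any two substrings within a factor $1+o(1)$ in time $(1+d)N^{o(1)}$. Its design follows the almost-linear approximation scheme for edit distance of OpenAI (2026), but its query time depends on the distance rather than on the lengths.
\end{abstract}

\section{Introduction}

Approximate pattern matching asks where, and how well, a pattern occurs in a text when errors are allowed. We measure errors by the edit distance $\ed$, which counts insertions, deletions and substitutions. Let $P$ be a pattern of length $w$ and $T$ a text of length $n\ge w$. Let $k_t$ be the least edit distance between $P$ and a (possibly empty) substring of $T$ ending at position $t$. Dynamic programming finds $k_1,\dots,k_n$ in time $O(nw)$~\cite{Sel80}, and a polynomial improvement would refute the Strong Exponential Time Hypothesis~\cite{BI15}.

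Following Chakraborty, Das and Kouck\'y~\cite{CDK19}, we call $\tilde k_1,\dots,\tilde k_n$ a \emph{$(c,k)$-approximation} if $k_t\le\tilde k_t\le ck_t+k$ for all $t$, and a \emph{$c$-approximation} if $k=0$. They compute an $O(1)$-approximation in time $\tO(nw^{3/4})$, where $\tO$ hides factors polynomial in $\log n$. We bring the factor down to $1+\epsilon$ and the exponent of $w$ down to $o(1)$.

\begin{theorem}\label{thm:offline}
For every fixed $\epsilon>0$, a randomized algorithm computes a $(1+\epsilon)$-approximation in time $\tO\big(n\cdot w^{O(1/\sqrt{\log\log w})}\big)$ with probability at least $1-1/n^3$.
\end{theorem}

In the online problem $P$ is known in advance, and $\tilde k_t$ is due as soon as the $t$-th symbol of $T$ has arrived. The online algorithm of~\cite{CDK19} gives an $(O(1),w^{8/9})$-approximation in amortized time $\tO(w^{47/54})$. It uses $\tO(w^{53/54})$ \emph{succinct space}, that is, memory in addition to a read-only copy of $P$. We prove two online results.

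\begin{theorem}\label{thm:online}
For every fixed $\epsilon>0$, a randomized online algorithm computes a $(1+\epsilon)$-approximation in worst-case time $\tO\big(w^{O(1/\sqrt{\log\log w})}\big)$ per symbol with probability at least $1-1/n^3$. Its space, and its time for preprocessing $P$, are $\tO(w^{1+o(1)})$.
\end{theorem}

\begin{theorem}\label{thm:succinct}
For all fixed $\epsilon>0$ and $0<\gamma\le1/5$, a randomized online algorithm computes a $(1+\epsilon)$-approximation in amortized time $\tO(w^{4\gamma+o(1)})$ and succinct space $\tO(w^{1-\gamma+o(1)})$ with probability $1-1/\poly(n)$. For a $(1+\epsilon,O(w^{2\gamma}))$-approximation the time drops to $\tO(w^{\gamma+o(1)})$.
\end{theorem}

The times in Theorems~\ref{thm:offline} and~\ref{thm:online} are optimal up to factors $w^{o(1)}$ and $\poly(\log n)$. With $\gamma=1/5$, Theorem~\ref{thm:succinct} improves the factor, the additive error, the time and the space of~\cite{CDK19} together. We do not achieve time $w^{o(1)}$ and succinct space $w^{1-\Omega(1)}$ at once, and we leave this open. The results are asymptotic, and the hidden constants are very large.

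The closest earlier work is the recent $(1+\epsilon)$-approximation of the edit distance of two strings in almost-linear time, due to OpenAI~\cite{OAI26}. One can call it once every $\epsilon k$ positions and treat $k\le\sqrt w$ by the $O(nk)$-time algorithm of Landau and Vishkin~\cite{LV89}. This gives time $\tO(nw^{1/2+o(1)})$ offline. The loss arises because each call reads $w$ symbols but settles only $\epsilon k$ positions. We therefore need calls that take time about $k$, and Theorem~\ref{thm:oracle} provides them.

The plan of our refinement procedure is that of~\cite{OAI26}. Crude estimates on a tree of intervals are improved in many passes. They confine an optimal alignment to narrow bands, except on a part that is controlled by a telescoping variance. Shared samples and optimistic online prediction keep the number of calls to the current pass small, and calls to earlier passes are counted separately. Exploiting the straightness of alignments at most scales goes back to Mao and Rubinstein~\cite{MR26}. We add initial estimates that are maintained online and are read without scanning the strings. We also organize the refinement so that every recursive call is charged to an estimate of its distance and never to a length. No statement of~\cite{OAI26} is used in our proofs.

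\subsection{Related work}

Deciding at every position whether $k_t\le k$ takes time $O(nk)$~\cite{LV89} or $\tO(n+k^3n/w)$~\cite{Koc26}. The streaming algorithm of Bhattacharya and Kouck\'y~\cite{BK23} does it with $\tO(k^2)$ space and time per symbol. Andoni and Onak~\cite{AO12} approximate the distances from $P$ to all length-$w$ substrings of $T$ in almost-linear time, within a factor $2^{O(\sqrt{\log w\log\log w})}$.

For two strings of length $N$, a constant factor was first reached in truly sub-quadratic time by Chakraborty et al.~\cite{CDGKS18}, and in time $N^{1+\delta}$ by Andoni and Nosatzki~\cite{AN20}. Bringmann et al.~\cite{BCFN22} distinguish distance $k$ from distance $kN^{o(1)}$ in time $kN^{o(1)}$ after preprocessing both strings. Kociumaka, Mukherjee and Saha~\cite{KMS23} maintain an $N^{o(1)}$-approximation under edits in time $N^{o(1)}$ per edit. Like us, they recompute the estimate for scale $k$ only once every $\Theta(k)$ steps.

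\section{Preliminaries}

Logarithms are binary, and we work on a word RAM in which a symbol fits in a word. We write $X_{(i,j]}$ for $X_{i+1}\cdots X_j$. We put $k_0=w$, so that $k_t\le w$ and $|k_t-k_{t+1}|\le1$. Removing the first symbol, or the last symbol, from each of two strings of equal length does not increase their distance. Consequently, if some intervals $I$ cover all positions of two such strings, then
\begin{equation}\label{eq:cover}
\ed(X,X')\le\sum_I\ed(X_I,X'_I).
\end{equation}
The \emph{distance} between pairs $(p,q)$ and $(p',q')$ is $|p-p'|+|q-q'|$. \emph{Lipschitz} means $1$-Lipschitz for this distance.

\paragraph*{The shift graph.}
Let $X$ be a substring of a string $Z$ with $|Z|\le N$, and pad $Z$ on both sides with a new blank symbol. A \emph{shift} is an integer in $[-N,N]$. The shift graph has a vertex $(i,s)$ for each $0\le i\le|X|$ and each shift $s$. The edge $(i-1,s)\to(i,s)$ costs $0$ if $X_i=Z_{i+s}$ and $1$ otherwise. The edges $(i-1,s)\to(i,s-1)$ and $(i,s)\to(i,s\pm1)$ cost $1$. For an interval $v=(i,j]$, let $D_v(p,q)$ be the cost of a cheapest path from $(i,p)$ to $(j,q)$.

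\begin{proposition}\label{prop:graph}
The function $D_v$ is Lipschitz, and $|p-q|\le D_v(p,q)\le|v|+|p-q|$. If $v$ is split into consecutive intervals $v_1,\dots,v_r$, then $D_v(p,q)$ is the minimum of $\sum_lD_{v_l}(s_{l-1},s_l)$ over shifts with $s_0=p$ and $s_r=q$. Moreover, $D_v(p,q)=\ed(X_v,Z_{(i+p,j+q]})$ if $i+p\le j+q$, and $D_v(p,q)=p-q$ otherwise.
\end{proposition}

\begin{proof}
Only the formula with $\ed$ needs an argument. An alignment is a path with unrestricted shifts. Clamping the shifts to $[-N,N]$ does not raise its cost, because shifts $|s|\ge N$ see only blanks. Conversely, take a path. For each position of $Z$ in $(i+p,j+q]$, keep the first step that consumes it. The other steps that consume a symbol of $Z$ are exactly as many as the backward steps $(i',s)\to(i',s-1)$. Turn the former into deletions, or drop them if they are insertions, and drop the backward steps. The result is an alignment of no larger cost.
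\end{proof}

The algorithm of~\cite{LV89} computes $D=D_v(p,q)$ with $O((1+D)^2)$ operations and longest common extension queries. With Karp--Rabin fingerprints~\cite{KR87} of the prefixes of $Z$, each such query takes time $\poly(\log N)$. If $|v|\le1$, a scan computes $D$ in time $O(1+D)$. ``With high probability'' will mean with probability $1-N^{-C}$ for a constant $C$ of our choice.

\section{Offline approximate pattern matching}\label{sec:offline}

All three theorems follow from the next one.

\begin{theorem}\label{thm:oracle}
Given $N$, a randomized data structure maintains a string $Z$ of length at most $N$. Appending a symbol takes worst-case time $N^{O(1/\sqrt{\log\log N})}$. A query consists of the endpoints of two substrings $X,Y$ of $Z$ and a cap $B\ge1$. It takes worst-case time $B\cdot N^{O(1/\sqrt{\log\log N})}$. With high probability it returns $\min\{B,d'\}$, where
\[
\ed(X,Y)\le d'\le\big(1+O(2^{-\sqrt{\log\log N}})\big)\,\ed(X,Y).
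\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:offline}]
It suffices to reach the factor $1+O(\epsilon)$, where $\epsilon\le1/8$ is a power of two. We may assume that $w$ is large, as otherwise dynamic programming suffices. For each $j\ge0$ we store $P$ followed by $T_{((j-5)w,(j+1)w]}$, truncated to the text, in a structure with $N=7w$. It serves the positions $t\in(jw,(j+1)w]$. We take medians over $O(\log n)$ independent copies, so we may assume that all queries are answered within a factor $1+\epsilon$.

For a power of two $B\le4w$, let $\Delta_B=\max\{1,\epsilon B\}$. Consider the suffixes of $T_{(0,t]}$ of lengths $w+i\Delta_B$ with $|i\Delta_B|\le B$, the lengths being truncated to $[0,t]$. Query each of these $O(1/\epsilon)$ suffixes against $P$ with cap $2B$. Let $\hat k(t,B)$ be the least answer below the cap, or $\infty$ if there is none, and put $\hat k(0,B)=w$. Always $\hat k(t,B)\ge k_t$. The length of a best match differs from $w$ by at most $k_t$, so
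\[
k_t\le B\quad\Longrightarrow\quad\hat k(t,B)\le(1+\epsilon)(k_t+\Delta_B-1).
\]
We compute $\hat k(\cdot,B)$ only at multiples of $\Delta_B$ and output
\begin{equation}\label{eq:output}
\tilde k_t=\min_B\big(\hat k(t_B,B)+t-t_B\big),
\end{equation}
where $t_B$ is any multiple of $\Delta_B$ with $0\le t-t_B\le2(\Delta_B-1)$. Then $\tilde k_t\ge k_t$. If $k_t=0$, the term $B=1$ is $0$. Otherwise take $2k_t\le B<4k_t$. Then $k_{t_B}\le k_t+2\epsilon B\le B$, and this term is at most $(1+O(\epsilon))k_t$. Each of the $O(\log w)$ values of $B$ needs $O(n/(\epsilon^2B))$ queries with cap $2B$, which gives the time bound.
\end{proof}

We now outline the proof of Theorem~\ref{thm:oracle}. We assume that $N$ is large. Let $L$ be the least power of two with $L\ge\log N$, and set
\[
m=\lceil\sqrt{\log L}\,\rceil,\quad\kappa=2^{-m},\quad F=2^{\lfloor m^2/100\rfloor},\quad M=F^m,\quad R=\lceil\kappa L\rceil,\quad\Lambda=L^{C_0},
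\]
where $C_0$ is a large constant. We will often use that $2^{O(m)}=L^{o(1)}$, $2^{O(m^2)}=L^{O(1)}$, $F=L^{1/100+o(1)}$, $\log M=\Theta(m^3)$ and $L=M^{o(1)}$.

Fix a query $X,Y$. Consider the complete $M$-ary tree of height $\lceil\log_MN\rceil=O(L/m^3)$ whose nodes of height $h$ are the consecutive intervals of length $M^h$, intersected with $(0,|X|]$. By Proposition~\ref{prop:graph}, $\ed(X,Y)$ is a value of $D$ at the root.

A \emph{table} $U$ assigns to each node $v$ an integer-valued Lipschitz function $U_v\ge D_v$ on pairs of shifts. It has \emph{ratio} $A$ if $U_v\le AD_v$ for all $v$. It has \emph{cost} $c$ if, for every $v$ of height $h$ and every $B\ge1$, the value $\min\{B,U_v(p,q)\}$ can be computed in time $c\Lambda^hB$. Tables are never written down. Their entries are evaluated on demand, and each random choice is stored in a dictionary when first used, so that a table is one fixed function throughout the query. A table has $N^{O(1)}$ entries, which permits union bounds over all of them.

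The algorithm has three phases. Each of the following lemmas holds with high probability.

\begin{lemma}[Sketching]\label{lem:sketch}
Spending time $2^{O(\sqrt L)}$ per appended symbol, we obtain for every query a table of ratio $2^{O(\sqrt L\log L)}$ and cost $L^{O(1)}$.
\end{lemma}

\begin{lemma}[Coarse refinement]\label{lem:coarse}
Let $A\ge ML^2$ be a power of two. A table of ratio $A$ and cost $c$ yields a table of ratio $A/2$ and cost $M^{O(1)}c$.
\end{lemma}

\begin{lemma}[Fine refinement]\label{lem:fine}
Let $1\le A\le ML^2$. A table of ratio $A$ and cost $c$ yields a table of ratio $1+O(\kappa A)$ and cost $M^{O(R)}c$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Start with Lemma~\ref{lem:sketch}, and apply Lemma~\ref{lem:coarse} $O(\sqrt L\log L)$ times to reach ratio $ML^2=2^{O(m^3)}$. Then $O(m^2)$ applications of Lemma~\ref{lem:fine} give ratio $1+O(\kappa)$. The final cost is $M^{O(\sqrt L\log L+m^2R)}=2^{O(m^5\kappa L)}=2^{o(L/m)}$. At the root, $\Lambda^h=2^{O(m^2\cdot L/m^3)}=2^{O(L/m)}$. A query that exceeds its time bound is stopped; this happens only if one of the lemmas has failed.
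\end{proof}

\section{Sketching phase}

This phase proves Lemma~\ref{lem:sketch}. It is a hashing version of the embedding of Ostrovsky and Rabani~\cite{OR07}, combined with min-hashing~\cite{Bro97} and with sampling at several precisions as in~\cite{AKO10}.

Let $G=2^{\lceil\sqrt L\rceil}$. For powers of two $\ell$ and $\beta$, we give every substring $X$ of $Z$ of length $\ell$ a label $h_{\ell,\beta}(X)$. If $\beta\le1$, the label is the fingerprint of $X$; we assume that no fingerprints collide. If $\beta>1$ and $\ell<G^2L^3\beta$, the label is a constant. Otherwise put $\ell'=\ell/G$ and $s=GL^3\beta\le\ell'$, and proceed as follows. All random choices are shared by all $X$.

\step1 Take the $G$ offsets $0,\ell',\dots,(G-2)\ell'$ and $\ell-\ell'-s$. The \emph{windows} of $X$ at offset $o$ are the strings $X_{(o+j,o+j+\ell']}$ for $0\le j<s$.

\step2 For $r=0,\dots,\log G$, put $\beta_r=\beta L^4/2^r$. Select each offset at level $r$ independently with probability $\min\{1,L^2/2^r\}$.

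\step3 For each selected $(r,o)$, consider the multiset of labels $h_{\ell',\beta_r}$ of the windows at $o$. Represent it by the set of $s$ pairs $(\text{label},i)$, where $i$ runs from $1$ to the multiplicity of the label. Every possible pair has a random priority, and the pair of least priority wins. The label of $X$ is the list of winners.

\subsection{Correctness of the sketching algorithm}

\begin{claim}\label{cl:labels}
For fixed $X,X'$ at distance $d$, we have $\Pr[h_{\ell,\beta}(X)\ne h_{\ell,\beta}(X')]\le d/\beta$. With high probability, equal labels imply $\ed(X,X')\le\alpha\beta$ for all $\ell,\beta,X,X'$, where $\alpha=2^{O(\sqrt L\log L)}$.
\end{claim}

\begin{proof}
We use induction on $\ell$. Fingerprints and constant labels satisfy both statements with $\alpha=G^2L^3$.

Fix an optimal alignment, and let $d_o$ count its edits within $X_{(o,o+\ell'+s]}$. Then $\sum_od_o=O(d)$. For all but $3d$ windows of $X$ at $o$, the first symbol is aligned with the first symbol of a window of $X'$ at $o$. This pairing is injective, and paired windows are at distance at most $2d_o$. So the two sets for $(r,o)$ differ in $O(d+sd_o/\beta_r)$ elements in expectation, and their winners differ with probability $O(d/s+d_o/\beta_r)$. The labels thus differ with probability at most
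\[
\sum_{r,o}L^22^{-r}\cdot O(d/s+d_o/\beta_r)=O(d/(\beta L))\le d/\beta.
\]

For the second statement, let $\alpha'$ be the factor for length $\ell'$. Let $e_o$ be the least distance between a window of $X$ and a window of $X'$ at $o$. If the labels are equal, every offset selected at level $r$ has $e_o\le\alpha'\beta_r$. On the other hand, if at least $2^r$ offsets have $e_o>\alpha'\beta_r$, then one of them is selected except with probability $e^{-L^2}$. So with high probability, equal labels imply for every $r$ that the $2^r$-th largest $e_o$ is at most $\alpha'\beta_r$. Hence $\sum_oe_o\le\sum_r2^r\alpha'\beta_r\le\alpha'\beta L^5$. The intervals $(o,o+\ell']$ cover all but $s$ positions, so \eqref{eq:cover} gives
\[
\ed(X,X')\le s+\sum_o(e_o+4s)\le(L^5\alpha'+5G^2L^3)\beta.
\]
The recursion has depth $O(\sqrt L)$, which gives the bound on $\alpha$.
\end{proof}

We keep $O(L)$ independent copies of the labels. For distinct $X,X'$ of length $\ell$, let $\est(X,X')=\alpha\beta$ for the least $\beta\ge1$ at which some copy gives equal labels. For equal strings let it be $0$. If the common length is not a power of two, add the estimates for the longest prefixes and the longest suffixes whose length is a power of two. By Claim~\ref{cl:labels} and \eqref{eq:cover}, with high probability $\ed\le\est\le8\alpha\cdot\ed$ for all pairs.

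For the queried string $X$ and a node $v=(i,j]$, define
\[
U_v(p,q)=\min\Big\{|v|+|p-q|,\ \min_a\big(|p-a|+|q-a|+\est(X_v,Z_{(i+a,j+a]})\big)\Big\},
\]
where $a$ ranges over the shifts for which $Z_{(i+a,j+a]}$ contains no blank. This is a table. Let $d=D_v(p,q)$, so that $D_v(p,p)\le2d$, and let $a$ be the allowed shift nearest to $p$. Counting blanks gives $\min\{|p-a|,|v|\}\le2d$. If $|v|\le2d$, the first term is at most $3d$. Otherwise $|p-a|\le2d$ and $D_v(a,a)\le6d$. So the ratio is $O(\alpha)$.

\subsection{Time complexity of the sketching algorithm}

For each $(\ell,\beta,r)$ we keep the set of Step~3 for the $s$ most recent substrings of length $\ell'$ in a balanced tree, and we record its winner at every position of $Z$. Appending a symbol removes one pair from this set and inserts one. Priorities have $O(L)$ bits and are drawn when first needed. A new label is a list of $O(GL)$ recorded winners, which a dictionary replaces by a short name. So an append takes time $G\cdot L^{O(1)}$. One value of $\est$ takes time $L^{O(1)}$, and only shifts with $|p-a|\le B$ matter for cap $B$. This proves Lemma~\ref{lem:sketch}.

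\section{Coarse refinement phase}

We first develop two tools that both refinement phases use.

\paragraph*{Nets and envelopes.}
Fix a table $\nu$, called the \emph{reference}, and a node $v$. Let $\spc(b)$ be the largest power of two not exceeding $\max\{1,b/L^4\}$. A pair $(p,q)$ with \emph{reference value} $b=\nu_v(p,q)$ is a \emph{net pair} if $\spc(b)$ divides $p$ and $q$. It is \emph{small} if $b\le M^4$ or $v$ is a leaf, and \emph{large} otherwise. The \emph{grid} $\G$ of a large net pair consists of the shifts within $4b$ of $p$ that are divisible by $\spc(b)/M$. It contains $p$ and $q$, and $|\G|=O(ML^4)$.

A subscript $i\in\{1,\dots,M\}$ refers to the $i$-th child of $v$. A \emph{route} is a sequence $s=(s_0,\dots,s_M)$ of shifts, and we write $U(s)=\sum_iU_i(s_{i-1},s_i)$. For any table $U$, a route $s$ stays within $U(s)$ of $s_0$, and $U(s)\ge D_v(s_0,s_M)$.

\begin{proposition}\label{prop:net}
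Let $u=\nu_v(p^\circ,q^\circ)$.
\begin{enumerate}
\item There is a net pair $(p,q)$ within distance $4u/L^4$ of $(p^\circ,q^\circ)$. Its reference value $b$ lies in $[u/2,2u]$. We call it the \emph{rounding} of $(p^\circ,q^\circ)$.
\item Suppose the rounding is large. Every route from $p^\circ$ to $q^\circ$ that stays within $u$ of $p^\circ$ becomes a route from $p$ to $q$ on $\G$ after its entries are moved by at most $6u/L^4$ in total.
\item On the grid of a large net pair of reference value $b$, we have $D_i\le11b$ for all $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\spc(u)=1$, the pair is its own rounding. Otherwise round both shifts towards zero to multiples of $2\spc(u)$. Then $b\le2u$, so $\spc(b)$ divides $2\spc(u)$. For the second part, the route stays within $3b$ of $p$, and each inner entry moves by at most $\spc(b)/M\le2u/(ML^4)$. For the third part, an optimal route from $p$ to $q$ costs at most $b$ and stays within $5b$ of every point of $\G$.
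\end{proof}

Suppose we are given integers (or $\infty$) $\raw_v(p',q')\ge D_v(p',q')$ on the large net pairs. On small net pairs we always put $\raw_v=D_v$. The \emph{envelope} of these values is
\[
U_v(p,q)=\min\Big\{\nu_v(p,q),\ \min_{\text{net }(p',q')}\big(\raw_v(p',q')+|p-p'|+|q-q'|\big)\Big\}.
\]
It is a table, and $U\le\nu$.

\begin{proposition}\label{prop:time}
A value of $U$ at a pair of reference value $u$ depends only on net pairs whose reference values $b$ satisfy $\sum(1+b)\le L^{10}(1+u)$. They can be found by calls to $\nu$ whose caps sum to at most $L^{10}(1+u)$.

Suppose moreover that $\nu$ has cost $c$, and that each raw value at a large net pair of height $h$ is computed as follows. We evaluate $U$ itself on the children, at grid pairs of total reference value $L^{O(1)}b$, and we spend additional time $c'\Lambda^hb$. Then $U$ can be evaluated in time $M^{O(1)}(c+c')\Lambda^h(1+u)$.
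\end{proposition}

\begin{proof}
Only net pairs within distance $u$ matter, and they have $b\le2u$. Fix a power of two $\beta\ge1$. The net pairs with $\lfloor\beta/2\rfloor\le b<\beta$ have both shifts divisible by $\spc(\beta/2)$ and satisfy $|p'-q'|\le\beta$. This leaves $O(L^8(1+u)/\beta)$ candidates, each of which is tested with cap $\beta$. Summing over $O(L)$ values of $\beta$ proves the first part.

The value $u$ is found by doubling the cap, and a small net pair takes time $M^{O(1)}(1+b)$. A large one makes at most $M|\G|^2\le b$ distinct calls to $U$. So the time $f_h$ per unit of $1+u$ satisfies $f_h\le L^Cf_{h-1}+M^C(c+c')\Lambda^h$ for a constant $C$ independent of $C_0$. We choose $C_0$ so that $\Lambda\ge2L^C$.
\end{proof}

\paragraph*{Sampling nearly parallel sequences.}
The next lemma compares many sequences for little more than the price of evaluating one of them. For a function $f_j$ on pairs and a sequence $a$, we abbreviate $f_j(a_{j-1},a_j)$ to $f_j(a)$.

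\begin{lemma}\label{lem:sample}
Let $W>0$, $0<\xi\le1/100$, $0\le e\le1$, and let $\rho\ge1$ be an integer. For $j=1,\dots,r$, let $0\le f_j\le H_j\le\nu_j$ be functions on $\G^2$, with $f_j$ and $\nu_j$ Lipschitz. The functions $\nu_j$ are known, and $H_j(x,y)$ can be probed at the price $\nu_j(x,y)$. Let $\A\subseteq\G^{r+1}$ be a set of sequences with known penalties $c(a)\ge0$. Assume that the entries $a_0$ lie in an interval of length $8W$, and that for all $a,a'\in\A$ and all $j$,
\[
\sum_l\nu_l(a)\le8W,\qquad|a_j-a'_j|\le2|a_0-a'_0|/\kappa+\xi W/r.
\]
Put $f^*=\min_{a\in\A}(c(a)+\sum_jf_j(a))$. A randomized procedure with total price at most
\[
W\rho\cdot\poly\big(1/\kappa,\,1/\xi,\,\log2r,\,\log2|\A|\big)
\]
outputs a value in $[f^*,\infty]$. If $H_j\le f_j+e\nu_j$ for all $j$, the output is at most $f^*+O(e+\xi)W$ with probability at least $1-2^{-\rho}$. The remaining work is polynomial in $r,|\A|,|\G|,\rho,1/\kappa,1/\xi$ and the bit length.
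\end{lemma}

\begin{proof}
If $\A$ is empty we output $\infty$. Let $\beta_j(a)$ be the least power of two that is at least $\nu_j(a)+W/r$. Then $\sum_j\beta_j(a)\le18W$, and there are $O(\log2r)$ possible scales $\beta$. For each scale fix a maximal $\xi\beta$-separated subset of $\G$. For $\beta=\beta_j(a)$, move $a_{j-1}$ and $a_j$ to the nearest points of that subset. Let $x_j(a)$ be the value of $H_j$ at the moved pair plus the distance moved. The price of this probe is at most $2\beta$, and $f_j(a)\le x_j(a)\le2\beta$. Under the hypothesis on $H_j$, also $x_j(a)\le f_j(a)+(2e+4\xi)\beta$.

We count the distinct probes of scale $\beta$. Divide $\A$ into $O(W/(\kappa\xi\beta))$ classes by cutting the range of $a_0$ into intervals of length $\kappa\xi\beta$. The members of a class differ by at most $3\xi\beta$ in every entry. Fix one member $a^\circ$. If $\beta_j(a)=\beta$ for some member $a$, then $\nu_j(a^\circ)+W/r\ge\beta/2-6\xi\beta\ge\beta/4$. There are at most $36W/\beta$ such $j$, and each gives $O(1)$ probes for the class. So there are $O(W^2/(\kappa\xi\beta^2))$ probes of scale $\beta$.

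A trial draws independent uniform $\theta_1,\dots,\theta_r\in[0,1]$. It makes those probes of $H_j$ whose scale $\beta$ satisfies $\theta_j\le\pi(\beta)=\min\{1,K\beta/W\}$. Its expected price is $O(KW\log(2r)/(\kappa\xi))$. If the price would exceed four times this bound, the trial returns $\infty$ without probing. Otherwise it estimates each $\sum_jx_j(a)$ by the sum of $x_j(a)/\pi(\beta_j(a))$ over the probed $j$.

This estimator is unbiased. Its random terms are independent and at most $2W/K$, and their total variance is $O(W^2/K)$. By Bernstein's inequality, for a suitable $K=O(\xi^{-2}\log2|\A|)$, all estimates are within $\xi W$ of their means with probability at least $3/4$. The trial picks the $a$ that minimizes penalty plus estimate, and returns the exact value $c(a)+\sum_jx_j(a)$ at a further price $O(W)$. This value is always at least $f^*$, and it meets the upper bound with probability at least $1/2$. We output the minimum of $\rho$ trials.
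\end{proof}

\paragraph*{The algorithm.}
Let the given table $\nu$ be the reference. We define an envelope $U$ by induction on the height. For a large net pair $(p,q)$, let $\A$ consist of the constant routes $(a,\dots,a)$ on $\G$ with $\sum_i\nu_i(a,a)\le8b$. Give each the penalty $|p-a|+|q-a|$. The raw value is the output of Lemma~\ref{lem:sample} with
\[
r=M,\quad f_i=H_i=U_i,\quad W=b,\quad e=0,\quad\xi=L^{-3},\quad\rho=L^2.
\]
It is at least $D_v(p,q)$ by Proposition~\ref{prop:graph}. The new table is $\max\{U,\lceil\nu/2\rceil\}$.

\subsection{Correctness of the coarse refinement}

With high probability all uses of Lemma~\ref{lem:sample} succeed. We show by induction that at height $h$,
\[
U_v\le\big(A/4+h\cdot O(M+A/L^3)\big)D_v.
\]
Fix $(p^\circ,q^\circ)$ with $d=D_v(p^\circ,q^\circ)$, an optimal route $s^\circ$, and the rounding $(p,q)$. If the rounding is small, then $U_v(p^\circ,q^\circ)\le d+8Ad/L^4\le Ad/4$.

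Otherwise take $a\in\G$ within $2Ad/(ML^4)$ of $p^\circ$. Since $s^\circ$ stays within $d$ of $p^\circ$, every table $U'$ satisfies
\[
\sum_iU'_i(a,a)\le U'(s^\circ)+2Md+4Ad/L^4.
\]
For $U'=\nu$ the right side is at most $3Ad/2$. So if $(a,\dots,a)\notin\A$, then $b<3Ad/16$, and $U_v(p^\circ,q^\circ)\le b+4Ad/L^4\le Ad/4$. If $(a,\dots,a)\in\A$, then Lemma~\ref{lem:sample} gives $U_v(p^\circ,q^\circ)\le U(s^\circ)+O(M+A/L^3)d$. We apply the induction hypothesis to the children and use $D(s^\circ)=d$.

As $h\le L$ and $A\ge ML^2$, the table $U$ has ratio $A/2$. So does $\max\{U,\lceil\nu/2\rceil\}$, because $A/2$ is an integer.

\subsection{Time complexity of the coarse refinement}

Lemma~\ref{lem:sample} has price $L^{O(1)}b$. It needs $\nu_i$ only where $\nu_i=O(b)$, so $M^{O(1)}$ calls with cap $O(b)$ suffice. Proposition~\ref{prop:time} therefore applies with $c'=M^{O(1)}c$. Given a cap $B$, we first test whether $\nu_v(p,q)\ge2B$. If so, the answer is $B$. If not, we evaluate $U$ in time $M^{O(1)}c\Lambda^hB$. This proves Lemma~\ref{lem:coarse}.

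\section{Min-cost paths under decreasing costs}\label{sec:local}

This section treats one large net pair $(p,q)$ of a node $v$. On the children of $v$ we are given tables $\nu=U^0\ge U^1\ge\dots\ge U^R$, and $U^\tau$ becomes available in \emph{pass} $\tau$. We may read the earlier tables freely, but should read little of the current one.

Let $\bar\nu$ be the minimum of $\nu(s)$ over routes from $p$ to $q$ on $\G$. We assume that $\lambda=(q-p)/\bar\nu$ is defined and that $|\lambda|<1-\kappa$. For $|x|\le y$ put $\varphi(x,y)=x^2/y+2y$, with $\varphi(0,0)=0$. For a route $s$ put $\varphi(s)=\sum_i\varphi(s_i-s_{i-1},\nu_i(s_{i-1},s_i))$.

\begin{lemma}\label{lem:local}
A randomized algorithm defines numbers $V_1\ge\dots\ge V_R\ge D_v(p,q)$ such that every route $s$ from $p$ to $q$ on $\G$ satisfies
\[
\sum_{\tau=1}^R\E V_\tau\le\sum_{\tau=1}^RU^\tau(s)+3\kappa^2\nu(s)+L^{1/5}\big(\varphi(s)-\varphi(q-p,\bar\nu)\big).
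\]
To compute $V_\tau$ it reads $U^0,\dots,U^{\tau-1}$ on $\G^2$, reads $U^\tau$ at pairs of total reference value $L^{O(1)}\bar\nu$, and spends additional time $M^{O(1)}$.
\end{lemma}

The point is that the error is a total over all $R$ passes, yet has no factor $R$. Let $\xi=\kappa^{C_1}$ for a large constant $C_1$, and let $\sigma=\kappa\xi/(4F)$.

\paragraph*{Rays.}
Group the $M=F^m$ children into an $F$-ary hierarchy of \emph{blocks}, where a block of rank $r$ consists of $F^r$ consecutive children. For a run $I$ of consecutive children and $x,y\in\G$, let $\nu(I;x,y)$ be the least $\nu$-cost of crossing $I$ from $x$ to $y$ with all shifts in $\G$. Define $U^\tau(I;x,y)$ likewise. These functions are Lipschitz.

Let $z$ be a block with sub-blocks $z_1,\dots,z_F$. For $a\in\G^{F+1}$ put $W_a=\nu(z;a_0,a_F)$. We call $a$ \emph{straight} if
\[
\sum_l\nu(z_l;a_{l-1},a_l)\le2W_a\quad\text{and}\quad\big|a_j-a_0-\lambda\,\nu(z_1\cup\dots\cup z_j;a_0,a_j)\big|\le\sigma W_a\ \text{ for all }j\ge1.
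\]
Subtract the second condition for two straight sequences $a,a'$. Since $|\lambda|\le1-\kappa$ and $\nu$ is Lipschitz, we get
\begin{equation}\label{eq:stable}
|a_j-a'_j|\le\big(2|a_0-a'_0|+\sigma W_a+\sigma W_{a'}\big)/\kappa.
\end{equation}
For each pair of endpoints that admits a straight sequence, we find one by dynamic programming and call it a \emph{ray} of $z$. By \eqref{eq:stable}, every straight sequence with the same endpoints as a ray $a$ stays within $\omega_a=\xi W_a/(2F)$ of it.

\paragraph*{Gates.}
We build a circuit. Each gate has a \emph{weight}, and each inner gate has a list of \emph{options}.

A \emph{block gate} $(z;x,y)$, with $x,y\in\G$, has weight $W=\nu(z;x,y)$. If $z$ has rank $0$, it is a leaf, and its value in pass $\tau$ is $U^\tau(z;x,y)$. Otherwise one option is the \emph{old value} $U^{\tau-1}(z;x,y)$. There is a further option for each ray $a$ of $z$ with $|x-a_0|+|y-a_F|\le W$. Its value is this distance plus the value of the corridor gate $(a;0,F;a_0,a_F)$.

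A \emph{corridor gate} $(a;j,j';x,y)$ exists for each ray $a$, each dyadic interval $(j,j']\subseteq(0,F]$ of length at least two, and all $x,y\in\G$ within $\omega_a$ of $a_j$ and $a_{j'}$, respectively. Its weight is
\[
\sum_{j<l\le j'}\big(\nu(z_l;a_{l-1},a_l)+W_a/F\big).
\]
Let $j''=(j+j')/2$. There is an option for each $x'\in\G$ within $\omega_a$ of $a_{j''}$. Its value is the sum of the values of $(a;j,j'';x,x')$ and $(a;j'',j';x',y)$. Here $(a;l-1,l;x,y)$ stands for the block gate $(z_l;x,y)$.

The root is the block gate $(v;p,q)$, of weight $\bar\nu$. There are $M^{O(1)}$ gates and options. Let $\opt_\tau$ be the value of a gate when every gate takes its least option. It is non-increasing in $\tau$ and at most the weight. For block gates it is at least $U^\tau(z;x,y)$. For block gates it is also Lipschitz in $(x,y)$, since the rays excluded by the distance condition cannot beat the old value.

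A \emph{selection} picks an option at the root, and recursively at each gate that a picked option uses. The two gates used by a corridor option together weigh no more than their parent. The gate used by a ray option weighs at most $3W_a\le6W$. So the gates of a selection have total weight at most
\begin{equation}\label{eq:selection}
O(m\log F)\,6^m\bar\nu\le\kappa^{-3}\bar\nu.
\end{equation}

\begin{claim}\label{cl:hint}
There are randomized \emph{hints} $H_\tau$ with $\opt_\tau\le H_\tau\le W$ at each gate of weight $W$. Computing one hint reads $U^\tau$ at total reference value $L^{O(1)}W$. With probability at least $1-L^{-2}$, all gates and passes satisfy $H_\tau\le\opt_\tau+\kappa^{12}W$.
\end{claim}

\begin{proof}
Leaves and gates of weight zero get their exact values. By the Lipschitz property, the value $\opt_\tau$ of a corridor gate lies between $\Sigma-2\omega_a(j'-j)$ and $\Sigma+|x-a_j|+|y-a_{j'}|$, where $\Sigma=\sum_{j<l\le j'}\opt_\tau(z_l;a_{l-1},a_l)$. Its hint is the latter expression with $H_\tau$ in place of $\opt_\tau$. This adds at most $2\xi$ to the error, measured relative to the weight.

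For an inner block gate, apply Lemma~\ref{lem:sample} with fresh randomness and $\rho=m^4$. The sequences are the rays among its options, the penalties are $|x-a_0|+|y-a_F|$, and $f_j,H_j,\nu_j$ are $\opt_\tau,H_\tau,\nu$ on the sub-block $z_j$. The hypotheses follow from $W_a\le2W$ and \eqref{eq:stable}. By the previous paragraph, $f^*$ exceeds the least value of a ray option by an amount in $[0,2\xi W]$. The hint is the minimum of the output and the old value.

There are $2^{O(m^3)}$ gates and passes, so all uses of the lemma succeed with probability at least $1-L^{-2}$. The relative error at rank $r$ then satisfies $e_0=0$ and $e_r\le C(e_{r-1}+\xi)$ for an absolute constant $C$. So it is at most $2^{O(m)}\xi$ at every gate, which is at most $\kappa^{12}$ if $C_1$ is large. Each rank multiplies the price by $2^{O(m)}$, for a total of $2^{O(m^2)}=L^{O(1)}$.
\end{proof}

\paragraph*{Choosing an option.}
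Using the hint alone would lose $\kappa^{12}W$ in every pass. The next lemma avoids this. It combines the update rule of Cesa-Bianchi, Mansour and Stoltz~\cite{CMS07} with optimistic predictions~\cite{RS13,SL14}.

\begin{lemma}\label{lem:learn}
Let $W,e>0$. Suppose each of $K$ options $o$ has losses $7W\ge\ell_0(o)\ge\ell_1(o)\ge\dots\ge0$, and that $H_\tau\le\min_o\ell_\tau(o)+eW$ for all $\tau\ge1$. There are distributions $\pi_\tau$, depending only on $W$, $e$, $\ell_0,\dots,\ell_{\tau-1}$ and $H_1,\dots,H_\tau$, such that every option $o^*$ satisfies
\[
\sum_{\tau=1}^R\E_{o\sim\pi_\tau}\min\{H_\tau,\ell_\tau(o)\}\le\sum_{\tau=1}^R\ell_\tau(o^*)+(\ln K+4)\sqrt e\,W.
\]
\end{lemma}

\begin{proof}
Put $x_\tau(o)=\min\{H_\tau,\ell_\tau(o)\}$, $y_\tau(o)=\min\{H_\tau,\ell_{\tau-1}(o)\}$ and $g_\tau=y_\tau-x_\tau$. Then $0\le g_\tau(o)\le eW$ and $g_\tau(o)\le\ell_{\tau-1}(o)-\ell_\tau(o)$. Hence $\sum_\tau g_\tau(o)^2\le7eW^2$. Let $\eta=1/(\sqrt e\,W)$ and $\alpha_1(o)=1$, and define
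\[
\pi_\tau(o)=\alpha_\tau(o)\exp(-\eta y_\tau(o))/Z_\tau,\qquad\alpha_{\tau+1}(o)=\alpha_\tau(o)\exp(-\eta y_\tau(o))\,(1+\eta g_\tau(o)),
\]
where $Z_\tau$ normalizes $\pi_\tau$. We have $\sum_o\alpha_{\tau+1}(o)\le Z_\tau\exp(\eta\E_{\pi_\tau}g_\tau)$. By Jensen's inequality, $\sum_o\alpha_\tau(o)\ge Z_\tau\exp(\eta\E_{\pi_\tau}y_\tau)$. Therefore
\[
\ln\sum_o\alpha_{R+1}(o)\le\ln K-\eta\sum_\tau\E_{\pi_\tau}x_\tau.
\]
On the other hand, $\ln(1+x)\ge x-x^2/2$ for $x\ge0$ gives $\ln\alpha_{R+1}(o^*)\ge-\eta\sum_\tau x_\tau(o^*)-7/2$. Comparing the two bounds proves the lemma.
\end{proof}

\paragraph*{The algorithm.}
At every gate, $V_0$ is the weight. At a leaf, $V_\tau$ is its value in pass $\tau$. At an inner gate of weight $W$, let $\ell_\tau(o)$ be the value of option $o$ when the gates it uses have their values $V_\tau$. For the old value we put $\ell_0=W$. These losses are non-increasing and at most $7W$. In pass $\tau$ the gate draws $o_\tau$ from the distribution $\pi_\tau$ of Lemma~\ref{lem:learn} with $e=\kappa^{12}$, using fresh randomness, and sets
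\[
V_\tau=\min\{V_{\tau-1},H_\tau,\ell_\tau(o_\tau)\}.
\]
A gate of weight zero has value zero. The output is $V_\tau$ at the root. We compute the distributions with $L^{O(1)}$ bits, so that the sampling error is negligible.

\subsection{Correctness of the min-cost path algorithm}

By induction, $V_\tau\ge\opt_\tau$ at every gate. So the output is at least $D_v(p,q)$, and $\ell_\tau(o)\ge\opt_\tau$ for every option.

Condition on all hints being accurate as in Claim~\ref{cl:hint}. The losses at a gate do not depend on that gate's own draws, so Lemma~\ref{lem:learn} applies, with $\ln K=O(m^3)$. Fix a selection, and let $\mathrm{val}_\tau$ be the value of the root in pass $\tau$ when the selected options are used. Apply the lemma at each gate of the selection, with $o^*$ the selected option. By \eqref{eq:selection} the errors sum to $O(m^3\kappa^3)\bar\nu$. Inaccurate hints contribute at most $L^{-2}R\bar\nu$ to the expectation. Therefore
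\begin{equation}\label{eq:regret}
\sum_\tau\E V_\tau\le\sum_\tau\mathrm{val}_\tau+\kappa^2\bar\nu.
\end{equation}

We now derive a selection from the route $s$. Put $\mu_i=\nu_i(s_{i-1},s_i)$ and $\delta_i=s_i-s_{i-1}$. For a run $I$ of children, let $W(I)$ be $\nu(I;\cdot,\cdot)$ at the shifts of $s$ at the ends of $I$, and define
\[
\mu(I)=\sum_{i\in I}\mu_i,\qquad\slk(I)=\mu(I)-W(I)\ge0,\qquad\dev(I)=\sum_{i\in I}|\delta_i-\lambda\mu_i|.
\]
If $I_1,I_2,\dots$ are disjoint runs in $I$, then $\sum_l\slk(I_l)\le\slk(I)$. Indeed, we can replace $s$ by a cheapest crossing on each $I_l$.

Call a block $z$ of positive rank \emph{good} if $\slk(z)+\dev(z)\le\sigma W(z)$, and \emph{bad} otherwise. In a good block, the shifts of $s$ at the boundaries of the sub-blocks form a straight sequence. The first condition holds because $\mu(z)\le2W(z)$. The left side of the second is at most $\dev(z)+\slk(z)$.

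Start at the root. At a good block, select the ray with the same endpoints as $s$, and at its corridor gates select the shifts of $s$. These are options by \eqref{eq:stable}, and the distance paid for the ray is zero. At a bad block $z$, select the old value. Summed over all passes, this exceeds the cost of $s$ on $z$ by at most
\[
\sum_{i\in z}\sum_\tau\big(U_i^{\tau-1}-U_i^\tau\big)(s_{i-1},s_i)\le\mu(z)\le2\big(\slk(z)+\dev(z)\big)/\sigma.
\]
The bad blocks that we reach are disjoint, so
\begin{equation}\label{eq:bad}
\sum_\tau\mathrm{val}_\tau\le\sum_\tau U^\tau(s)+2\big(\slk(v)+\dev(v)\big)/\sigma.
\end{equation}

Let $Q=\sum_i(\delta_i-\lambda\mu_i)^2/\mu_i$, omitting the terms with $\mu_i=0$, for which $\delta_i=0$. Expand the squares, using $\sum_i\delta_i=\lambda\bar\nu$ and $\sum_i\mu_i=\bar\nu+\slk(v)$. This gives
\[
\varphi(s)-\varphi(q-p,\bar\nu)=Q+(2-\lambda^2)\,\slk(v)\ge Q+\slk(v).
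\]
For $\zeta=\sigma\kappa^2$, the inequality of arithmetic and geometric means gives $\dev(v)\le\zeta\nu(s)+Q/\zeta$. So the last term of \eqref{eq:bad} is at most
\[
2\kappa^2\nu(s)+\frac2{\sigma^2\kappa^2}\big(\varphi(s)-\varphi(q-p,\bar\nu)\big).
\]
Since $2/(\sigma\kappa)^2=L^{1/50+o(1)}$ and $\bar\nu\le\nu(s)$, combining this with \eqref{eq:regret} proves the inequality of Lemma~\ref{lem:local}.

\subsection{Time complexity of the min-cost path algorithm}

The rays and weights depend only on $\nu$. The values and hints of earlier passes depend only on earlier tables and stored random choices. All of them can be computed in time $M^{O(1)}$. In pass $\tau$ we compute the hint of the root, draw its option, and recurse only into the gates used by that option. The visited gates form a selection. By \eqref{eq:selection} and Claim~\ref{cl:hint}, we read $U^\tau$ at total reference value $L^{O(1)}\bar\nu$. This completes the proof of Lemma~\ref{lem:local}.

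\section{Fine refinement phase}

We now prove Lemma~\ref{lem:fine}. Let $U^{\rm in}$ be the given table, and let $J=\lceil\sqrt L\rceil\le R$.

\step1 We build a nearly subadditive table $\nu$. At heights divisible by $J$, let $\nu=U^{\rm in}$. At other heights, $\nu$ is an envelope with reference $U^{\rm in}$. Its raw value at a large net pair is the minimum of $\nu(s)$ over the routes between the two shifts on the grid. As $\nu\le U^{\rm in}$, the table $\nu$ has ratio $A$. If $J$ does not divide the height of $v$, then every route $s$ from $p$ to $q$ satisfies
\begin{equation}\label{eq:subadd}
\nu_v(p,q)\le\nu(s)+O\big(U^{\rm in}_v(p,q)/L^4\big).
\end{equation}
This is trivial if $\nu(s)\ge U^{\rm in}_v(p,q)$. Otherwise $s$ stays within $U_v^{\rm in}(p,q)$ of $p$, and Proposition~\ref{prop:net} applies.

\step2 From now on $\nu$ is the reference. Let $U^0=\nu$. We define envelopes $U^1\ge\dots\ge U^R$ by induction on the height. Consider a large net pair $(p,q)$ of reference value $b$, with $\bar\nu$ as in Section~\ref{sec:local}. If $\bar\nu>b/\kappa$ or $|q-p|\ge(1-\kappa)\bar\nu$, call the pair \emph{easy}, and let its raw value be $\bar\nu$ in every pass. Otherwise its raw value in pass $\tau$ is $\lfloor V_\tau\rfloor$ from Lemma~\ref{lem:local}. Each net pair uses its own randomness.

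\step3 The new table is the minimum of $O(L)$ independent copies of $U^R$.

\subsection{Correctness of the fine refinement}

On the cone $|x|\le y$ we have $\varphi\le3y$, $|\partial\varphi/\partial x|\le2$ and $1\le\partial\varphi/\partial y\le2$. Define
\[
\Psi_v(p,q)=\sum_{\tau=1}^R\E U^\tau_v(p,q)+L^{1/5}\varphi\big(q-p,\nu_v(p,q)\big).
\]
This function changes by $O(R)$ per unit of distance.

\begin{claim}
At height $h$ we have $\Psi_v\le\psi_hD_v$, where
\[
\psi_h=R\big(1+O(\kappa A)\big)+h\cdot O\big(\kappa^2A+RA/L^4\big)+\big(\lfloor h/J\rfloor+1\big)\cdot O(L^{1/5}A).
\]
\end{claim}

\begin{proof}
Fix $(p^\circ,q^\circ)$ with $d=D_v(p^\circ,q^\circ)$. Its rounding $(p,q)$ is at distance at most $4Ad/L^4$. If the rounding is large, Proposition~\ref{prop:net} turns an optimal route $s^\circ$ into a route $s$ from $p$ to $q$ on $\G$, moving it by at most $6Ad/L^4$. In particular $\bar\nu\le\nu(s)\le2Ad$.

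Suppose first that the rounding is small or easy. If it is small, its raw value is exact. If $\bar\nu>b/\kappa$, then $\nu_v(p^\circ,q^\circ)\le2b\le4\kappa Ad$. If $|q-p|\ge(1-\kappa)\bar\nu$, the raw value is at most $(d+4Ad/L^4)/(1-\kappa)$. In each case $U_v^\tau(p^\circ,q^\circ)\le(1+O(\kappa A))d$ for all $\tau\ge1$. The $\varphi$-term of $\Psi_v$ is at most $3L^{1/5}Ad$, so the claim holds. This includes $h=0$.

Otherwise condition on the tables of the children, apply Lemma~\ref{lem:local} to $s$, and take expectations. We obtain
\begin{align*}
\Psi_v(p^\circ,q^\circ)\le{}&\sum_i\Psi_i(s_{i-1},s_i)+O\big(\kappa^2A+RA/L^4\big)d\\
&+L^{1/5}\big[\varphi(q^\circ-p^\circ,\nu_v(p^\circ,q^\circ))-\varphi(q-p,\bar\nu)\big].
\end{align*}
The bracket is always at most $3Ad$. If $J$ does not divide $h$, then \eqref{eq:subadd} gives $\nu_v(p,q)\le\bar\nu+O(Ad/L^4)$, and the bracket is at most $O(Ad/L^4)$. Replacing $s$ by $s^\circ$ changes the sum by $O(RAd/L^4)$. By induction, the sum for $s^\circ$ is at most $\psi_{h-1}D(s^\circ)=\psi_{h-1}d$.
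\end{proof}

Since $h\le L$ and $R\ge\kappa L$, we have $\psi_h/R=1+O(\kappa A)$. The tables decrease with $\tau$, so $\E U_v^R\le\Psi_v/R\le(1+O(\kappa A))D_v$. Apply Markov's inequality to $U^R_v-D_v\ge0$. Each entry of each copy is at most $(1+O(\kappa A))D_v$ with probability at least $1/2$. So with high probability the table of Step~3 has ratio $1+O(\kappa A)$.

\subsection{Time complexity of the fine refinement}

Recall that $A\le M^{O(1)}$. Consider an entry of $\nu$ with true distance $d$, at a height not divisible by $J$. By Propositions~\ref{prop:net} and~\ref{prop:time}, it needs entries of $\nu$ on the children whose true distances $d'$ satisfy $\sum(1+d')\le M^{O(1)}(1+d)$. The recursion ends after fewer than $J$ levels, so the entry takes time $M^{O(J)}c\Lambda^h(1+d)$.

To evaluate any table with a cap $B$, we first test whether $U^{\rm in}_v(p,q)\ge AB$. If so, then $d\ge B$, and the answer is $B$. If not, then $d\le\nu_v(p,q)<AB$. Hence $\nu$ has cost $c_0=M^{O(J)}c$.

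Let $c_\tau\Lambda^h(1+u)$ bound the time for an entry of $U^\tau$ of reference value $u$. A raw value in pass $\tau$ reads $U^\tau$ on the children at total reference value $L^{O(1)}\bar\nu\le L^{O(1)}b/\kappa=L^{O(1)}b$. It also reads $M^{O(1)}$ entries of earlier tables, each of reference value at most $11Ab$. Proposition~\ref{prop:time} gives
\[
c_\tau\le M^{O(1)}\sum_{\tau'<\tau}c_{\tau'},
\]
so $c_R\le M^{O(R)}c$. With the test above, the new table has cost $M^{O(R)}c$. This proves Lemma~\ref{lem:fine}, and with it Theorems~\ref{thm:oracle} and~\ref{thm:offline}.

\section{Online approximate pattern matching}

\begin{proof}[Proof of Theorem~\ref{thm:online}]
We schedule the algorithm of Section~\ref{sec:offline} online. The structure for $(jw,(j+1)w]$ is started at time $(j-6)w$. During the next $w$ steps it receives $P$, and after that it receives the text as it arrives. The first few structures receive $P$ during preprocessing. A structure is discarded at time $(j+2)w$, so $O(1)$ of them are alive at a time, each in $O(\log n)$ copies.

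The computation of $\hat k(t,B)$ starts at each multiple $t$ of $\Delta_B$ and is spread evenly over the steps $t,\dots,t+\Delta_B-1$. It works with the string $Z$ as it was at time $t$, whose labels are not changed by later appends. So at every time $t$ there is a finished value $\hat k(t_B,B)$ with $t-t_B\le2(\Delta_B-1)$, as \eqref{eq:output} requires. Each $B$ takes time $\tO(w^{O(1/\sqrt{\log\log w})})$ per step. The memory of a structure or of a query is bounded by the time spent on it.
\end{proof}

To reach sublinear space we apply Theorem~\ref{thm:oracle} to short pieces only. For small distances we use the following result.

\begin{theorem}[Bhattacharya and Kouck\'y~\cite{BK23}]\label{thm:bk}
Given $k$, a randomized streaming algorithm reads $P$ and then $T$, using $\tO(k^2)$ space and $\tO(k^2)$ time per text symbol. With probability $1-1/\poly(n)$, after each symbol it reports $k_t$ if $k_t\le k$, and otherwise reports that $k_t>k$.
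\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:succinct}]
Again $\epsilon\le1/8$ is a power of two, $w$ is large, and we take medians of $O(\log n)$ copies. Let $\ell=\Theta(w^{1-\gamma})$ and $g=\Theta(w^\gamma)$ be powers of two. Let $K(t,j)$ be the least distance between $P_{(0,j]}$ and a suffix of $T_{(0,t]}$. Then $k_t=K(t,w)$ and $|K(t,j)-K(t,j+1)|\le1$.

For the latest multiple $t$ of $\ell$ we store upper bounds $\tilde K(t,j)\ge K(t,j)$ at the multiples $j$ of $g$, starting with $\tilde K(0,j)=j$. Two sweeps replace them by $\min_{j'}(\tilde K(t,j')+|j-j'|)$. The same formula defines $\tilde K(t,j)$ for the other $j$.

\smallskip\noindent{\bf Completed blocks.}
When $X=T_{(t,t+\ell]}$ has arrived, initialize $\tilde K(t+\ell,j')=\min\{j',\tilde K(t,j')+\ell\}$. For each power of two $\beta\in[g,2\ell/\epsilon]$, put $\Delta=\max\{g,\epsilon\beta\}$. For multiples $i,j,j'$ of $\Delta$, try to improve $\tilde K(t+\ell,j')$ by the candidates
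\begin{align*}
&\tilde K(t,j)+\ed(X,P_{(j,j']})&&\text{if }j\le j'\text{ and }|j'-j-\ell|\le4\beta,\\
&\ed(X_{(i,\ell]},P_{(0,j']})&&\text{if }i\le\ell\text{ and }|\ell-i-j'|\le4\beta.
\end{align*}
The distances are replaced by queries with cap $8\beta$, and answers equal to the cap are ignored. Finish with the two sweeps.

Cut an optimal alignment for $K(t,j)$ at the block boundaries. It uses at most $2w$ text symbols, so it has $O(w/\ell)$ pieces. Consider a piece of cost $d\le\ell/\epsilon$. Take $\max\{d,g\}\le\beta<2\max\{d,g\}$, and round the ends of the piece down to multiples of $\Delta$. The corresponding candidate and the sweeps account for this piece at cost $(1+O(\epsilon))d+O(g)$. A piece of cost $d>\ell/\epsilon$ uses at most $d+\ell$ pattern symbols, so the initial values and the sweeps account for it at cost $d+2\ell+O(g)$. Hence
\[
\tilde K(t,j)\le(1+O(\epsilon))K(t,j)+O(w^{2\gamma}).
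\]

Each $\beta$ needs $O(w/(\epsilon^2\beta))$ queries. They involve substrings of $P$ of length $O(\ell/\epsilon)$, each of which lies in one of $O(w/\ell)$ overlapping windows of $P$ of length $O(\ell/\epsilon)$. We process the windows one at a time, building a structure for $X$ followed by the window. A block thus takes time $\tO(w^{1+o(1)})$ and space $\tO(\ell w^{o(1)}+w/g)$.

\smallskip\noindent{\bf Inside a block.}
Consider time $t+r$ with $0\le r<\ell$, and put $k=k_{t+r}$. The upper bound $\tilde K(t,w)+r$ is at most $(1+O(\epsilon))k+O(w^{2\gamma})$ if $k\ge\ell/\epsilon$. If $k<\ell/\epsilon$, a best match starts before time $t$. Then
\[
k=K(t,j)+\ed(T_{(t,t+r]},P_{(j,w]})\quad\text{for some $j$ with }|w-j-r|\le k.
\]
We keep a structure for the last $O(\ell/\epsilon)$ symbols of $P$ followed by the current block. For each power of two $B\le4\ell/\epsilon$ and each multiple $r$ of $\Delta_B$, we redefine $\hat k(t+r,B)$. It is the least value of $\tilde K(t,j)$ plus the answer to the query $(T_{(t,t+r]},P_{(j,w]})$ with cap $2B$, where capped answers are ignored. Here $j\le w$ ranges over the $O(1/\epsilon)$ values for which $w-j-r$ is a multiple of $\Delta_B$ in $[-B,B]$. Rounding $j$ to such a value costs at most $2(\Delta_B-1)$.

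We output the smaller of $\tilde K(t,w)+r$ and \eqref{eq:output}, with multiples of $\Delta_B$ counted from $t$. As in Section~\ref{sec:offline}, this is a $(1+O(\epsilon),O(w^{2\gamma}))$-approximation. The amortized time is $\tO(w^{\gamma+o(1)})$, and the succinct space is $\tO(w^{1-\gamma+o(1)})$.

\smallskip\noindent{\bf Removing the additive error.}
Run the algorithm of Theorem~\ref{thm:bk} in parallel with $k=\lceil w^{2\gamma}/\epsilon\rceil$, and use its answer whenever it reports $k_t$. At all other positions the additive error is $O(\epsilon k_t)$. This adds $\tO(w^{4\gamma})$ to the time and to the space, and $4\gamma\le1-\gamma$.
\end{proof}

\end{document}
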